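\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Disk}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddc}{dd^c}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\title[Unique ergodicity in the affine plane]{Unique ergodicity in the affine plane for generic polynomial differential equations}
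\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a generic polynomial differential equation on $\C^2$, Dinh and Sibony proved that the only harmonic current of finite mass is carried by the line at infinity. We determine how the solutions are distributed in $\C^2$ itself. The affine plane carries a directed positive harmonic current, unique up to a constant and of infinite mass, and every solution equidistributes towards it. Out of a hyperbolic time $R$, a solution spends a time $R^{\beta+o(1)}$ in a given ball, where $\beta\in(1/2,1)$ is the root of an explicit equation in the eigenvalues at infinity. The proof shows that Brownian motion along the leaves keeps returning from infinity, and that these returns contract the holonomy faster than exponentially in their number.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and motivation}
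Let $P,Q$ be coprime polynomials with $\max(\deg P,\deg Q)=d\geq2$. The solutions of the complex differential equation
\begin{equation}\label{eq:ode}
\frac{dz_1}{dt}=P(z_1,z_2),\qquad \frac{dz_2}{dt}=Q(z_1,z_2)
\end{equation}
define a singular holomorphic foliation $\F$ of $\Proj^2(\C)$. For Lebesgue-almost every $(P,Q)$ the following holds, and we assume it throughout.
\begin{itemize}
\item[(H)] All the singularities of $\F$ in $\Proj^2(\C)$ are hyperbolic, and the line at infinity $L_\infty$ is the only invariant algebraic curve.
\end{itemize}
For almost every $(P,Q)$, the leaves in $\C^2$ are also dense (Khuda\u{\i}-Verenov) and the foliation is ergodic for the Lebesgue measure (Ilyashenko). See \cite{IY} and the introduction of \cite{DS} for these facts. It is then natural to ask how the leaves are distributed.

The known answer is degenerate. Dinh-Sibony \cite{DS} proved that the averages of any leaf converge to $L_\infty$, and Lequen \cite{Lequen} proved that in $\C^3$ they converge to a current carried by the plane at infinity. So the proportion of time that a solution spends in a bounded region tends to zero. These theorems do not say how fast it does so, how this time is shared between two bounded regions, or whether the answer depends on the solution. We settle these three questions for equation \eqref{eq:ode}.

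\subsection{Statement and related results}
A \emph{harmonic current} is a positive $\ddc$-closed $(1,1)$-current directed by $\F$. On $\Proj^2(\C)$, with hyperbolic singularities and no invariant algebraic curve, there is a unique one of mass $1$, by Forn\ae ss-Sibony \cite{FS}. Dinh-Nguy\^en-Sibony \cite{DNS} extended this to compact K\"ahler surfaces. In our setting the result is the following.

\begin{thm}[Dinh-Sibony \cite{DS}]\label{thm:DS}
Under \textup{(H)}, every harmonic current on $\Proj^2(\C)$ is a multiple of the current of integration on $L_\infty$.
\end{thm}

We consider harmonic currents on $\C^2$, with no condition on their growth. The line $L_\infty$ contains $d+1$ singular points $p_1,\dots,p_{d+1}$. Let $\lambda_j\notin\R$ be the quotient of the eigenvalue transverse to $L_\infty$ by the tangent eigenvalue at $p_j$, and put
\[
\theta_j:=\pi-|\arg\lambda_j|\in(0,\pi),\qquad D(s):=-\sum_{j=1}^{d+1}|\Im\lambda_j|\cot(s\theta_j).
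\]
The function $D$ is strictly increasing on $(0,1]$ and $D(1/2)<0$. Moreover $D(1)=\sum\Re\lambda_j=1$, by the Camacho-Sad formula \cite{CS}. So there is a unique $\beta\in(1/2,1)$ with
\begin{equation}\label{eq:beta}
\sum_{j=1}^{d+1}|\Im\lambda_j|\cot(\beta\theta_j)=0.
\end{equation}
Let $\omega$ be the Fubini-Study form.

\begin{thm}\label{thm:main}
Under \textup{(H)}, there exists a non-zero harmonic current $T$ on $\C^2$, and it is unique up to a multiplicative constant. It satisfies
\[
\int_{\|z\|\leq R}T\wedge\omega=(\log R)^{1-\beta+o(1)}\qquad\text{as }R\to\infty.
\]
\end{thm}

From now on, ``leaf'' means a leaf contained in $\C^2$. We will see that one leaf has a closure $\M\subset\C^2$ which lies in the closure of every leaf, and that $\M$ is the support of $T$. When the leaves are dense, $\M=\C^2$. A \emph{reference form} is a form $g=\chi\omega$, where $\chi\geq0$ is smooth, has compact support in $\C^2$ and does not vanish identically on $\M$. A \emph{test form} is a smooth real $(1,1)$-form with compact support in $\C^2$.

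For a regular point $p\in\C^2$, let $\phi\colon\Disk\to L_p$ be a universal covering of its leaf with $\phi(0)=p$. The Nevanlinna currents of the leaf are
\[
N_r^p(\alpha):=\int_0^r\frac{dt}{t}\int_{\Disk(t)}\phi^*\alpha,\qquad 0<r<1.
\]

\begin{thm}[Geometric Birkhoff theorem]\label{thm:birkhoff}
For every regular point $p\in\C^2$, every reference form $g$ and every test form $\alpha$, we have, as $r\to1$,
\[
\frac{N_r^p(\alpha)}{N_r^p(g)}\longrightarrow\frac{T(\alpha)}{T(g)},\qquad
N_r^p(g)=\Big(\log\frac1{1-r}\Big)^{\beta+o(1)},\qquad
N_r^p(\omega)\asymp\log\frac1{1-r}.
\]
\end{thm}

In particular the averages $N^p_r/N^p_r(\omega)$ leave a large ball at the rate $\big(\log\frac1{1-r}\big)^{\beta-1+o(1)}$. This gives the speed, on compact subsets of $\C^2$, of the convergence to $L_\infty$ proved in \cite{DS}.

The same behaviour is visible on a single Brownian path. Let $A_t(\alpha)$ be the integral of $\alpha$ along a Brownian path in the leaf up to time $t$ (see subsection \ref{sub:BM}). For example, $A_t(\chi\omega)$ is the Fubini-Study time elapsed, weighted by $\chi$.

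\begin{thm}[Random ergodic theorem]\label{thm:random}
For every regular point $p\in\C^2$, every reference form $g$ and every test form $\alpha$, almost every Brownian path from $p$ satisfies, as $t\to\infty$,
\[
A_t(g)\to\infty,\qquad \frac{A_t(\alpha)}{A_t(g)}\to\frac{T(\alpha)}{T(g)},\qquad \frac{\log A_t(g)}{\log A_t(\omega)}\to\beta.
\]
\end{thm}

Thus Brownian motion is null recurrent in $\C^2$. On its own leaf, it is transient:

\begin{coro}\label{coro:green}
Under \textup{(H)}, every leaf in $\C^2$ has a Green function.
\end{coro}

This answers Problem 6.1(i) of \cite{DSproblems} when $L_\infty$ is the only invariant curve. Other problems from that list were recently solved by Chen \cite{Chen}.

\begin{rem}
We prove nothing in higher dimension. In the setting of \cite{Lequen}, the plane at infinity attracts nearby Brownian paths with positive probability, so recurrence is not to be expected. The returns used here come from the fact that the current at infinity is a curve passing through singular points.
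\end{rem}

\subsection{Outline of proof}
We follow the scheme ``contraction, then similarity'' of Deroin-Kleptsyn \cite{DK}, which Deroin-Dupont-Kleptsyn \cite{DDK} and Lequen \cite{Lequen} have used in the presence of singularities. In those works the contraction comes from a Lyapunov exponent for a finite harmonic measure, and in the singular case from the integrability theorem of Nguy\^en \cite{Nguyen}. Neither is available here. We do not use theorem \ref{thm:DS} either.

\begin{itemize}
\item \emph{Recurrence.} The height $\log\|z\|$ drifts upwards along a Brownian path. But near $p_j$ a leaf is a planar sector of angle $\theta_j$, as in \cite{FS}. One edge of the sector follows $L_\infty$, and the other follows the transverse separatrix back to the finite part. Gluing homogeneous harmonic functions on these sectors, we build functions comparable to $(\log\|z\|)^s$ away from the separatrices. They are superharmonic for $s<\beta$ and subharmonic for $s>\beta$. Such functions are a classical tool for Brownian motion in a wedge \cite{VW}.
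\item \emph{Contraction.} A path coming back at distance $e^{-a}$ from a transverse separatrix has contracted its holonomy by about $e^{-a}$. Because $\beta<1$, the depth $a$ has a heavier tail than any of the possible expansions. So the derivative of the holonomy is almost surely integrable in time.
\item \emph{Similarity.} This integrability lets us couple paths from nearby points for all time. With recurrence, it forces all ratio averages to have the same limit.
\end{itemize}
Deducing uniqueness of an infinite invariant measure from recurrence and local contraction is an idea that goes back to Babillot-Bougerol-\'Elie \cite{BBE}; see also \cite{BBS}.

\subsection{Organisation of the proof}
Section \ref{sect:background} fixes notations. Section \ref{sect:geometry} describes the closures of the leaves and constructs the functions just mentioned. Sections \ref{sect:recurrence}, \ref{sect:contraction} and \ref{sect:similarity} carry out the three steps, and the theorems are proved in section \ref{sect:conclusion}.

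\section{Background}\label{sect:background}

\subsection{Notations}
We write $\ddc=\frac i\pi\partial\overline\partial$ and $u=\frac12\log(1+\|z\|^2)$, so that $\omega=\ddc u$ has integral $1$ on a line. The singular set of $\F$ in $\Proj^2(\C)$ is denoted by $S$. Derivatives of functions, and inequalities between $(1,1)$-forms, are understood along the leaves. The letters $c,C$ denote positive constants that may change from line to line, and $A\asymp B$ means $cB\leq A\leq CB$.

\subsection{Local model of hyperbolic singularities}
By Poincar\'e's theorem, each singular point has coordinates $(x,y)$, defined near the closure of the bidisc $\B=\{|x|<1,|y|<1\}$, in which $\F$ is given by $x\partial_x+\lambda y\partial_y$ with $\lambda\notin\R$. We take the closed bidiscs small and disjoint. Those centred in $\C^2$, which we call \emph{finite}, avoid $L_\infty$. In the bidisc $\B_j$ at $p_j$ we have $L_\infty=\{y=0\}$ and $\lambda=\lambda_j$.

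A plaque of $\B$ not contained in an axis is parametrised by $w\mapsto(x_0e^{-w},y_0e^{-\lambda w})$, with $|x_0|=|y_0|=1$. The parameter ranges over the sector $\{\Re w>0,\ \Re\lambda w>0\}$, whose angle is $\pi-|\arg\lambda|$. The closure of such a plaque contains both axes. A punctured axis is covered by a half-plane in the variable $w$.

Fix a smooth conformal metric along $\F$ on $\Proj^2(\C)\setminus S$ which equals $|dw|^2$ on the bidiscs. Let $\nabla$ and $\Delta$ be its gradient and Laplacian. Let $\sigma$ be its area form divided by $2\pi$, so that $\ddc f=(\Delta f)\sigma$. We have $\omega\asymp(|x|^2+|y|^2)\sigma$ on the bidiscs and $\omega\asymp\sigma$ elsewhere.

We use the Poincar\'e metric only through the following result of Glutsyuk \cite{Glutsyuk} and Lins Neto \cite{LN}, see also \cite{NguyenSurvey}. For a foliation of degree at least $2$ with non-degenerate singularities, every leaf is covered by $\Disk$, and $\omega$ is bounded by a constant times the Poincar\'e area form.

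\subsection{Harmonic currents}
A harmonic current gives no mass to $S$. In a flow box with plaques $V_\eta$ it can be written $\int h_\eta[V_\eta]\,d\mu(\eta)$, where $\mu$ is a positive measure and the $h_\eta$ are positive harmonic functions; see \cite{BS,DS}. In particular the support of a non-zero harmonic current on $\C^2$ contains a leaf.

\subsection{Brownian motion on the leaves}\label{sub:BM}
Following Garnett \cite{Garnett}, let $(B_t)$ be the diffusion with generator $\Delta$ on the leaves. Its law and expectation, when $B_0=p$, are written $\Prob_p$ and $\E_p$. The leaves are complete with uniformly bounded geometry, so $B_t$ is defined for all $t$. We use two standard facts.
\begin{itemize}
\item[(B1)] The maximal displacement during $[0,1]$, measured in the universal cover, has expectation at most $C$. For $t\in[1/2,1]$, the probability that $B_t$ lies in a given leafwise ball is bounded below in terms of its radius and of its distance to $p$.
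\item[(B2)] Let a planar Brownian motion start at distance $h$ from the boundary of a half-plane. The probability that it moves by more than $L$ before exiting is at most $Ch/L$. The probability that its exit time exceeds $L$ is at most $Ch/\sqrt L$.
\end{itemize}
For a $(1,1)$-form $\alpha$ put
\[
A_t(\alpha):=\int_0^t\frac\alpha\sigma(B_s)\,ds.
\]
Then $f(B_t)-A_t(\ddc f)$ is a local martingale. By conformal invariance, another choice of metric would only reparametrise $t$. Let $e_r$ be the exit time from $\Disk(r)$ of the path lifted by $\phi$. It tends to $\infty$ as $r\to1$, and
\begin{equation}\label{eq:jensen}
N_r^p(\alpha)=\E_pA_{e_r}(\alpha),\qquad N_r^p(\ddc f)=\E_pf(B_{e_r})-f(p).
\end{equation}

\section{Geometry of the foliation}\label{sect:geometry}

\subsection{Closures of leaves}

\begin{lem}\label{lem:closure}
The closure $Z$ of a leaf in $\Proj^2(\C)$ contains $L_\infty$ and the axis $\{x=0\}$ of every $\B_j$.
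\end{lem}

\begin{proof}
If $Z$ contains a regular point of $L_\infty$, it contains $L_\infty$. The leaf then meets each $\B_j$ off the axes, and we are done.

Otherwise $Z$ meets a neighbourhood of $L_\infty$ only along the axes $\{x=0\}$. Let $Z'$ be the set of regular points of $Z$ whose plaque is not isolated in $Z$. It is invariant and bounded in $\C^2$. By the local model, every point of $\overline{Z'}$, singular or not, is the centre of a holomorphic disc contained in $\overline{Z'}$. The maximum principle for $\|z\|^2$ shows that $Z'$ is empty. So $Z\setminus S$ is an analytic curve in $\Proj^2(\C)\setminus S$. By the theorems of Remmert-Stein and Chow, $Z$ is algebraic, contrary to (H).
\end{proof}

Fix a point $o\neq p_1$ on the axis $\{x=0\}$ of $\B_1$, and let $\M$ be the closure of its leaf in $\C^2$. By the lemma, $\M$ lies in the closure of every leaf. Hence $T(g)>0$ for every non-zero harmonic current $T$ on $\C^2$ and every reference form $g$.

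\begin{lem}\label{lem:access}
Let $K\subset\C^2\setminus S$ be compact, $U\subset\C^2$ an open set meeting $\M$, and $g$ a reference form. There exist a compact set $U_0\subset U$ and $c>0$ such that $\Prob_p(B_1\in U_0)\geq c$ and $\E_pA_1(g)\geq c$ for all $p\in K$.
\end{lem}

\begin{proof}
Each point of $K$ is joined to $U$ by a path in its leaf, and this path lifts to nearby leaves. By compactness, we can choose these paths of bounded length and ending in a compact subset of $U$. Now apply (B1). For the second claim take $U=\{g>0\}$.
\end{proof}

\subsection{Lyapunov functions near infinity}
Choose a smooth function $b$ on $\C^2$ which equals $-\log|y|$ on each $\B_j$, and such that $b-u$ extends smoothly to $\Proj^2(\C)$. Its first two derivatives along the leaves are bounded. On $\{b\geq b_0\}$, with $b_0$ large, define
\[
a:=-\log|x|\in(0,\infty]\ \text{ on each }\B_j,\qquad a:=0\ \text{ elsewhere}.
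\]
On a sector, $a=\Re w$ and $b=\Re\lambda_jw$. The closure of $\{a\leq1,\ b\geq b_0\}$ in $\Proj^2(\C)$ contains no singular point. Fix a smooth function $\vartheta\colon\R\to[0,1]$ which vanishes on $(-\infty,1/2]$ and equals $1$ on $[1,\infty)$. Let $\omega_\infty$ be the restriction of $\omega$ to $L_\infty$. In $\B_j$ we regard it as a form in the variable $x$, so that $\omega_\infty\asymp e^{-2a}\sigma$.

\begin{lem}\label{lem:poisson}
Let $\kappa_1,\dots,\kappa_{d+1}\in\R$ and $m=1+\sum\kappa_j$. Write $\kappa$ for the function equal to $\kappa_j$ on $\B_j$ and to $0$ elsewhere. There is a smooth function $\psi$ near $L_\infty$, depending only on $x$ in each $\B_j$, such that $f=b+\kappa\vartheta(a)a+\psi$ satisfies
\[
\ddc f=m\omega+O(e^{-b})\sigma\ \text{ on }\{a\leq1\},\qquad \ddc f=\ddc\psi=m\omega_\infty\ \text{ on }\{1\leq a<\infty\}.
\]
\end{lem}

\begin{proof}
The leafwise form $\ddc(b+\kappa\vartheta(a)a)$ vanishes for $a\geq1$. For $a\leq1$ it extends smoothly to $L_\infty$. Indeed, if $y$ is a local equation of $L_\infty$ which is constant on plaques, then $b+\log|y|$ is smooth. We obtain a smooth form $\Theta$ on $L_\infty$.

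The term $\ddc b=\omega+\ddc(b-u)$ contributes $1$ to $\int\Theta$. The function $\vartheta(a)a$ equals $-\log|x|$ near $p_j$, so the $j$-th term contributes $\kappa_j$. Thus $\int\Theta=m$, and we can solve $\ddc\psi=m\omega_\infty-\Theta$ on $L_\infty$. Any smooth extension of $\psi$ depending only on $x$ in the $\B_j$ works.
\end{proof}

\begin{prop}\label{prop:lyap}
Let $s\in(0,1)$, $s\neq\beta$. For $b_s$ large enough there is a Borel function $\Phi_s$ on $\{b\geq b_s\}$, smooth along the leaves with bounded first and second derivatives, such that:
\begin{enumerate}
\item $|\Phi_s|\leq Cb^s$;
\item $\Phi_s\geq cb^s$ on $\{a\leq1\}$, and everywhere if $s<\beta$;
\item $\operatorname{sign}(s-\beta)\,\ddc\Phi_s\geq c\,(b^{s-1}\omega+b^{s-2}\sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
On a sector of $\B_j$ take polar coordinates $(\rho,\varphi)$, with $\varphi=0$ on the edge $a=0$. Then $a=\rho\sin\varphi$ and $b=|\lambda_j|\rho\sin(\theta_j-\varphi)$. The function
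\[
G:=(|\Im\lambda_j|\,\rho)^s\,\frac{\sin s(\theta_j-\varphi)}{\sin s\theta_j}
\]
is harmonic and depends only on $(a,b)$. It equals $b^s$ on the edge $a=0$, and $0\leq G\leq Cb^s$. We set $G=0$ on the axis $\{x=0\}$. For small $\varphi$,
\[
G/b^s=1+s(\cot\theta_j-\cot s\theta_j)\varphi+O(\varphi^2),\qquad a/b=\varphi/|\Im\lambda_j|+O(\varphi^2).
\]
Since $|\Im\lambda_j|\cot\theta_j=-\Re\lambda_j$, we obtain, for $a\leq1$ and $b$ large,
\begin{equation}\label{eq:expansion}
G=b^s+s\kappa_j\,a\,b^{s-1}+O(b^{s-2}),\qquad \kappa_j:=-\Re\lambda_j-|\Im\lambda_j|\cot s\theta_j.
\end{equation}
The derivatives of the remainder are also $O(b^{s-2})$. By the Camacho-Sad formula $1+\sum\kappa_j=D(s)$, which has the sign of $s-\beta$. Let $\psi$ and $f$ be given by lemma \ref{lem:poisson} for these $\kappa_j$, and put
\[
\Phi^0:=b^s+\vartheta(a)(G-b^s)+sb^{s-1}\psi,\qquad \Phi_s:=\Phi^0-\eps\operatorname{sign}(s-\beta)\,b^s,
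\]
with $\eps>0$ small. Properties (1) and (2) and the bounds on the derivatives hold for $b_s$ large. To prove (3), write $\pm$ for the sign of $s-\beta$.

On $\{a\leq1\}$, formula \eqref{eq:expansion} gives
\[
\ddc\Phi^0=sb^{s-1}\ddc f+O(b^{s-2})\sigma=sD(s)b^{s-1}\omega+O(b^{s-2})\sigma.
\]
There $\Delta b^s=O(b^{s-1})$ and $\omega\asymp\sigma$. So (3) holds if we choose $\eps$ small and then $b_s$ large.

On $\{a\geq1\}$ we have $\Phi^0=G+sb^{s-1}\psi$, with $|\nabla\psi|\leq Ce^{-a}$. We also have $\Delta b^s=-s(1-s)|\lambda_j|^2b^{s-2}$. Hence, including on the axis $a=\infty$,
\[
\pm\Delta\Phi_s\geq c\,b^{s-1}e^{-2a}+c\,\eps\,b^{s-2}-Cb^{s-2}e^{-a}-Cb^{s-3}.
\]
The quantity $b^{s-2}e^{-a}$ is $b^{-1/2}$ times the geometric mean of $b^{s-1}e^{-2a}$ and $b^{s-2}$. So both error terms are absorbed when $b_s$ is large. Since $\omega\leq C(e^{-2a}+e^{-2b})\sigma$, this gives (3).
\end{proof}

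\section{Recurrence}\label{sect:recurrence}

Fix $0<s_0<\beta<s_1<1$. Take $b_1$ so large that $\Phi_{s_0}$ and $\Phi_{s_1}$ are defined on $\{b\geq b_1\}$, and that the finite bidiscs lie in $\{b<b_1\}$. We also ask that the function $f_*$ given by lemma \ref{lem:poisson} for $\kappa_j=-1$ be superharmonic on $\{b\geq b_1\}$. This is possible because $m=-d<0$ in that case. Let $\tau$ be the exit time from $\{b>b_1\}$.

\begin{lem}\label{lem:return}
If $b(p)\geq b_1$, then
\[
\E_p\int_0^\tau b(B_t)^{s_0-2}\,dt\leq Cb(p)^{s_0},\qquad \Prob_p(\tau>L)\leq Cb(p)^{s_0}L^{-s_0/2}.
\]
\end{lem}

\begin{proof}
The function $\Phi_{s_0}\asymp b^{s_0}$ is positive and satisfies $-\Delta\Phi_{s_0}\geq cb^{s_0-2}$. This gives the first bound. It also shows that $b$ reaches $\sqrt L$ before $\tau$ with probability at most $Cb(p)^{s_0}L^{-s_0/2}$. If this does not happen and $\tau>L$, the integral is at least $L^{s_0/2}$. Markov's inequality concludes.
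\end{proof}

The next lemma says that returns take place very close to the transverse separatrices. For $b_2>b_1$, put $O:=\{b>b_2\}\setminus\bigcup_j\overline{\B_j}$. This open set meets $\M$, by lemma \ref{lem:closure}.

\begin{lem}\label{lem:deep}
Let $b_2$ be large enough and let $O_0\subset O$ be compact. Then, for all $p\in O_0$ and all large $L$,
\[
\E_p\min(a(B_\tau),L)\geq cL^{1-s_1}.
\]
\end{lem}

\begin{proof}
Let $\tau'$ be the minimum of $\tau$ and of the first time at which $a+b=L$. The function $\Phi_{s_1}$ is subharmonic, so
\[
cb_2^{s_1}\leq\Phi_{s_1}(p)\leq Cb_1^{s_1}+CL^{s_1}\,\Prob_p\big((a+b)(B_{\tau'})=L\big).
\]
For $b_2$ large, the last probability is therefore at least $cL^{-s_1}$. Next, $f_*$ is superharmonic and $f_*\geq b-a-C$, so $\E_pb(B_{\tau'})\leq\E_pa(B_{\tau'})+C$. It follows that
\[
2\,\E_pa(B_{\tau'})\geq\E_p(a+b)(B_{\tau'})-C\geq cL^{1-s_1}-C.
\]
By the strong Markov property, it now suffices to prove
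\begin{equation}\label{eq:sector}
\E_q\min(a(B_\tau),L)\geq c\,a(q)\qquad\text{whenever }b(q)\geq b_1\text{ and }(a+b)(q)\leq L.
\end{equation}
This is clear if $a(q)=0$ or $b(q)=b_1$. Otherwise $q$ lies in a sector $\{a>0,\ b>b_1\}$ of some $\B_j$. Take polar coordinates $(\rho,\varphi)$ at its vertex, with $a=\rho\sin\varphi$, and fix $\gamma\in(1,\pi/\theta_j)$. Consider the harmonic function
\[
U:=a-\delta L^{1-\gamma}\rho^\gamma\sin\gamma\varphi.
\]
On the sector, $\rho^\gamma\sin\gamma\varphi\asymp a\rho^{\gamma-1}$. So for a small constant $\delta$ we have $U(q)\geq a(q)/2$, and $U\leq\min(a,CL)$ on the whole sector. Being bounded above, $U(B_t)$ is a submartingale until the exit from the sector. It vanishes on the edge $a=0$, and an exit through the other edge takes place at time $\tau$. This proves \eqref{eq:sector}.
\end{proof}

Let $K$ be the set $\{b\leq b_1\}$ minus the open finite bidiscs. It is a compact subset of $\C^2\setminus S$. Define
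\[
\tau_0:=\inf\{t\geq0:B_t\in K\},\qquad \tau_{n+1}:=\inf\{t\geq\tau_n+1:B_t\in K\}.
\]

\begin{prop}\label{prop:rec}
Let $p\in\C^2$ be regular. Almost surely, all the $\tau_n$ are finite, the path visits every neighbourhood of $o$ at arbitrarily large times, and $A_t(g)\to\infty$ for every reference form $g$.
\end{prop}

\begin{proof}
The path leaves the finite bidiscs by (B2), and it leaves $\{b>b_1\}$ by lemma \ref{lem:return}. So the $\tau_n$ are finite. Now apply lemma \ref{lem:access} on each interval $[\tau_n,\tau_n+1]$, together with the conditional Borel-Cantelli lemma.
\end{proof}

\section{Contraction}\label{sect:contraction}

For a vector $v$ of the normal bundle of $\F$ at a regular point $q$, let $|v|$ be its Fubini-Study norm divided by $\dist(q,S)$. Let $H_t$ be the logarithm of the derivative, in this norm, of the holonomy along $B|_{[0,t]}$. The aim of this section is the following.

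\begin{prop}\label{prop:contraction}
There exists $\delta>0$ such that for every regular $p\in\C^2$, almost surely $H_t\leq-t^\delta$ for all large $t$.
\end{prop}

We need two estimates on $H$. First, in a bidisc,
\[
|v|\asymp\frac{|(x\,dy-\lambda y\,dx)(v)|}{|x|^2+|y|^2},
\]
and the flow multiplies the form $x\,dy-\lambda y\,dx$ by $e^{-(1+\lambda)w}$. Using compactness outside the bidiscs, we see that $H$ varies by at most $C(1+\ell)$ between points at distance $\ell$ in the universal cover of a leaf.

Second, consider the form $dy/y-\lambda_j\,dx/x$ in $\B_j$, and the forms $dy/y$ in flow boxes along $L_\infty$ whose plaques are $\{y=\text{const}\}$. They all vanish on the leaves and have residue $1$ along $L_\infty$. Patch them by a partition of unity into a form $\Omega$ which equals the first one on $\B_j$. In a flow box, $\Omega=F\,dy/y$ with $F$ smooth and $F=1$ on $L_\infty$. Let $v$ be a normal vector transported by the holonomy, and put $\widehat H:=\log|\Omega(v)|$. This function is constant on the sectors of $\B_j$. Increasing $b_1$ if necessary, we get on $\{b\geq b_1,\ a<\infty\}$
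\begin{equation}\label{eq:log}
|\nabla\widehat H|+|\Delta\widehat H|\leq Ce^{-b},\qquad \log|v|=\widehat H-|a-b|+O(1).
\end{equation}

\begin{lem}\label{lem:cycle}
There are non-negative functions $Y,Z$ of the path up to time $\tau_1$ such that, for $B_0=p\in K$,
\[
\sup_{t\leq\tau_1}H_t\leq Z,\qquad H_{\tau_1}\leq Z-Y.
\]
Moreover, uniformly in $p\in K$ and for all large $L$,
\[
\Prob_p(Z>L)\leq C/L,\qquad \Prob_p(\tau_1>L)\leq CL^{-s_0/2},\qquad \E_pe^{-Y/L}\leq1-cL^{-s_1}.
\]
\end{lem}

\begin{proof}
We cut $[0,\tau_1]$ into three phases, of which the last two may be empty.

The first phase is $[0,1]$. Let $\ell_0$ be its maximal displacement, so that $\E_p\ell_0\leq C$.

If $B_1$ lies in a finite bidisc or in a set $\B_j\cap\{b>b_1\}$, the second phase lasts until the path leaves this set. In the variable $w$, the path then stays in a half-plane whose boundary is within $C\ell_0$ of $B_1$. By (B2), the maximal displacement $\ell_1$ of this phase satisfies $\Prob_p(\ell_1>L)\leq C/L$. Its duration exceeds $L$ with probability at most $C/\sqrt L$. During these two phases, $|H_t|\leq C(1+\ell_0+\ell_1)$.

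Now either the path is in $K$ and we have reached $\tau_1$, or it is at a point $q$ with $a(q)=0$ and $b_1<b(q)\leq C(1+\ell_0+\ell_1)$. In the latter case, the third phase lasts until the exit from $\{b>b_1\}$. The function $a$ stays finite during it, because the discs $\{x=0,\ b>b_1\}$ can only be entered through $b=b_1$.

Let $V$ be the oscillation of $\widehat H$ during the third phase. By \eqref{eq:log}, the drift and the quadratic variation of $\widehat H(B_t)$ are bounded by $C\int e^{-b(B_t)}dt$. So lemma \ref{lem:return} and Doob's inequality give $\E_qV\leq Cb(q)^{s_0}$. As $s_0<1$, the expectation of $b(q)^{s_0}$ is bounded. Hence $\E_pV\leq C$, and lemma \ref{lem:return} gives the bound on $\tau_1$.

By \eqref{eq:log}, between the start of the third phase and a time $t$ in it, $H$ increases by at most
\[
V+b(q)-|a-b|(B_t)+C.
\]
So we may take $Z=C(1+\ell_0+\ell_1+V)$ and $Y=a(B_{\tau_1})$, with $V=Y=0$ if there is no third phase.

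Finally, by lemma \ref{lem:access}, $B_1$ lies in a fixed compact set $O_0\subset O$ with probability at least $c$. Lemma \ref{lem:deep} then gives $\E_p\min(Y,L)\geq cL^{1-s_1}$. The last claim follows from $1-e^{-x}\geq\frac12\min(x,1)$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:contraction}]
Let $Y_n,Z_n$ be the variables attached to $[\tau_n,\tau_{n+1}]$, and fix $1<\gamma'<\gamma<1/s_1$. By the strong Markov property and lemma \ref{lem:cycle} with $L=n^\gamma$,
\[
\Prob_p\Big(\sum_{k<n}Y_k\leq n^\gamma\Big)\leq e\,(1-cn^{-\gamma s_1})^n,
\]
which is summable. Next choose $\nu<1$ with $\nu\gamma'>1$. We have $\E_pZ_k^\nu\leq C$ and $(\sum Z_k)^\nu\leq\sum Z_k^\nu$, so
\[
\Prob_p\Big(\sum_{k\leq n}Z_k>n^{\gamma'}\Big)\leq Cn^{1-\nu\gamma'}.
\]
This is summable along powers of $2$. Hence almost surely $\sum_{k\leq n}Z_k=O(n^{\gamma'})$. The same argument with a moment of order less than $s_0/2$ gives $\tau_n=O(n^M)$ for a constant $M$. For $n$ large and $t\in[\tau_n,\tau_{n+1}]$ we therefore have
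\[
H_t\leq H_{\tau_0}+\sum_{k\leq n}Z_k-\sum_{k<n}Y_k\leq-\tfrac12n^\gamma.
\]
Any $\delta<\gamma/M$ works.
\end{proof}

\begin{proof}[Proof of corollary \ref{coro:green}]
Suppose that a leaf $L$ has no Green function, so that Brownian motion on $L$ is recurrent. Let $g_0\geq0$ be a smooth area form of mass $1$ with compact support in $L$. Start the path with law $g_0$, and let $t_1<t_2<\cdots$ be the jumps of a Poisson process of intensity $dA_t(g_0)$. They are all finite.

On the universal cover, the chain $(B_{t_n})$ has kernel $\mathcal G(x,y)g_0(y)$, where $\mathcal G$ is the Green function of $-\ddc+g_0$. This function is symmetric and invariant under the deck group. So the law of the pair of lifts of $(B_0,B_{t_n})$, taken modulo the deck group, is invariant under exchanging the two points. This exchange turns $H_{t_n}$ into $-H_{t_n}$. Thus $H_{t_n}\geq0$ with probability at least $1/2$ for every $n$, which contradicts proposition \ref{prop:contraction}.
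\end{proof}

\section{Similarity}\label{sect:similarity}

In this section we fix a reference form $g$ and a test form $\alpha$ with $|\alpha|\leq Cg$. We study the bounded random variable
\[
\Lambda:=\limsup_{t\to\infty}\frac{A_t(\alpha)}{A_t(g)}.
\]

\begin{prop}\label{prop:similarity}
Let $p\in\C^2$ be regular. As $p'\to p$, the law of $\Lambda$ under $\Prob_{p'}$ converges in total variation to its law under $\Prob_p$.
\end{prop}

As in \cite{DK,Lequen}, we discretise the paths. We use steps of bounded size in complex time, which makes a comparison of heat kernels unnecessary.

\subsection{Uniform charts}
Cover $\Proj^2(\C)$ by finitely many coordinate charts, each with a holomorphic vector field defining $\F$. Assign a chart to each regular point $p$, in a Borel way, so that $p$ is at a definite distance from its boundary. Points near $S$ are assigned the linear charts. Let $\varphi_p^\zeta$ be the flow of the corresponding field, and $n_p$ a unit vector orthogonal to this field at $p$. In the coordinates of the chart, put
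\[
\Sigma_p(\eta):=p+\eta\,\dist(p,S)\,n_p,\qquad E_p(\xi,\eta):=\varphi_p^\xi(\Sigma_p(\eta)).
\]
The maps $E_p$ are local biholomorphisms, and $\dist(p,E_p(\xi,\eta))\leq C(|\xi|+|\eta|)$.

\begin{lem}\label{lem:charts}
There exists $r_0>0$ with the following property. If $|\zeta|\leq r_0$ and $q=\varphi_p^\zeta(p)$, then for $|\eta|\leq c$ we have
\[
\varphi_p^\zeta(\Sigma_p(\eta))=E_q(k(\eta),h(\eta)),
\]
where $k$ and $h$ are holomorphic, $|k(\eta)|\leq C|\eta|$ and $|h(\eta)|\leq|h'(0)\eta|\,(1+C|\eta|)$.
\end{lem}

\begin{proof}
Dilate the coordinates by $1/\dist(p,S)$. This does not change a linear field. So the maps $E_p$, $E_q$ and $\varphi_p^\zeta$ now range over normal families, on domains of fixed size, with Jacobians bounded below. Hence $k$ and $h$ are defined and bounded on a fixed disc, they vanish at $0$, and $|h'(0)|\geq c$. The Cauchy estimates give the result.
\end{proof}

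The map $h$ is the holonomy from $\Sigma_p$ to $\Sigma_q$. Note that $|\Sigma_p'(0)|\asymp1$ in the norm of section \ref{sect:contraction}.

\subsection{Discretisation}
Fix a smooth radial probability density $\varrho$ on $\C$, supported in $\{r_0/2\leq|\zeta|\leq r_0\}$. Given $q_n$, choose a radius with the law of $|\zeta|$ under $\varrho$. Run a planar Brownian motion from $0$ until it reaches this radius, at a point $\zeta_n$. Its image under $\zeta\mapsto\varphi_{q_n}^\zeta(q_n)$ is, after a change of time, a piece of leafwise Brownian path. It ends at
\[
q_{n+1}:=\varphi_{q_n}^{\zeta_n}(q_n).
\]
Concatenating these pieces gives a Brownian path with $B_{t_n}=q_n$, and the $\zeta_n$ are independent with density $\varrho$. The metric is comparable to $|d\zeta|^2$ on each piece, so almost surely $t_n\geq cn$ for large $n$. The construction remains valid if step $n$ uses the field assigned to another point very close to $q_n$, chosen in terms of the past.

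The conditional expectation of $A_{t_{n+1}}(\alpha)-A_{t_n}(\alpha)$ given the past is
\begin{equation}\label{eq:step}
\alpha_n:=\int_\C W(\zeta)\,\big(\zeta\mapsto\varphi_{q_n}^\zeta(q_n)\big)^*\alpha,\qquad W(\zeta):=\int_\C\log^+\Big|\frac{\zeta'}\zeta\Big|\,\varrho(\zeta').
\end{equation}
Define $g_n$ in the same way. For a fixed vector field, \eqref{eq:step} is a Lipschitz function of the base point, because $\alpha$ is smooth on $\Proj^2(\C)$.

\begin{lem}\label{lem:discrete}
Almost surely $\sum g_n=\infty$ and $\Lambda=\limsup_n\big(\sum_{j<n}\alpha_j\big)/\big(\sum_{j<n}g_j\big)$.
\end{lem}

\begin{proof}
From any point of a step, the expected remaining increment of $A(g)$ is at most $C$. By the Markov property, the increment of $A(g)$ over step $n$ has conditional second moment at most $Cg_n$. So $A_{t_n}(g)-\sum_{j<n}g_j$ and $A_{t_n}(\alpha)-\sum_{j<n}\alpha_j$ are martingales with bracket at most $C\sum_{j<n}g_j$.

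If $\sum g_j$ were finite, $A_{t_n}(g)$ would converge, contrary to proposition \ref{prop:rec}. So the sum diverges and both martingales are $o(\sum_{j<n}g_j)$. Since the $g_j$ are bounded, $A_{t_{n+1}}(g)/A_{t_n}(g)\to1$, which takes care of the intermediate times.
\end{proof}

\subsection{Coupling}

\begin{proof}[Proof of proposition \ref{prop:similarity}]
Let $(q_n)$ be the chain starting at $p$. Let $k_n,h_n$ be the maps of lemma \ref{lem:charts} for step $n$, and put $m_n:=\prod_{j<n}|h_j'(0)|$. Then $m_n\asymp\exp H_{t_n}$, so $\sum m_n<\infty$ almost surely by proposition \ref{prop:contraction}. Given $\eps>0$, choose $M\geq1$ with $\Prob_p(\sum m_n>M)<\eps$.

Write $p'=E_p(\xi_0,\eta_0)$ and $\eps_0=|\xi_0|+|\eta_0|$. We construct a chain $(q_n')$ starting at $p'$. Suppose that $q_n'=E_{q_n}(\xi_n,\eta_n)$. Since $\varrho$ is smooth, we can draw $\zeta_n$ and $\zeta_n'$, each with density $\varrho$, so that $\zeta_n'=\zeta_n-\xi_n$ except with probability at most $C|\xi_n|$. Put $q_{n+1}':=\varphi_{q_n}^{\zeta_n'}(q_n')$. If the draw succeeds, then
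\[
q_{n+1}'=\varphi_{q_n}^{\zeta_n}(\Sigma_{q_n}(\eta_n))=E_{q_{n+1}}(\xi_{n+1},\eta_{n+1}),\qquad \xi_{n+1}=k_n(\eta_n),\quad\eta_{n+1}=h_n(\eta_n).
\]
We stop coupling at the first failure, or as soon as $\sum_{j\leq n}m_j>M$, and let the chains continue independently. Filling in the steps with Brownian pieces conditioned on their endpoints gives paths of laws $\Prob_p$ and $\Prob_{p'}$.

Suppose that $\eps_0M$ is small enough. As long as the coupling runs, lemma \ref{lem:charts} gives, by induction,
\[
|\eta_n|\leq\eps_0m_n\exp\Big(C\sum_{j<n}|\eta_j|\Big)\leq2\eps_0m_n.
\]
Hence $\sum(|\xi_n|+|\eta_n|)\leq C\eps_0M$ over these steps. The coupling therefore runs for ever with probability at least $1-\eps-C\eps_0M$.

On this event $\sum\dist(q_n,q_n')<\infty$, and the two chains use the same vector fields. By \eqref{eq:step}, the sums $\sum_{j<n}\alpha_j$ for the two chains differ by a bounded amount, and so do the sums $\sum_{j<n}g_j$. By lemma \ref{lem:discrete}, the two paths have the same value of $\Lambda$.
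\end{proof}

\begin{lem}\label{lem:constant}
There is a constant to which $\Lambda$ is equal $\Prob_p$-almost surely, for every regular $p\in\C^2$.
\end{lem}

\begin{proof}
Fix $x\in\R$ and put $F(p)=\Prob_p(\Lambda>x)$. Since $A_t(g)\to\infty$, the variable $\Lambda$ does not depend on any initial segment of the path. So $F(B_t)$ is a bounded martingale, and it converges to the indicator function of $\{\Lambda>x\}$. The function $F$ is continuous at $o$ by proposition \ref{prop:similarity}. The path visits every neighbourhood of $o$ at arbitrarily large times, so the limit is $F(o)$. Thus $F$ is identically $0$ or identically $1$.
\end{proof}

\section{Conclusion of the proof}\label{sect:conclusion}

\subsection{Existence}
Fix a regular point $p\in\C^2$ and a reference form $g$, and write $N_r=N_r^p$. By \eqref{eq:jensen} and proposition \ref{prop:rec}, $N_r(g)\to\infty$ as $r\to1$.

\begin{lem}\label{lem:bounded}
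For every compact set $K'\subset\C^2$, we have $N_r(\mathbf 1_{K'}\omega)\leq C(N_r(g)+1)$.
\end{lem}

\begin{proof}
If $K'$ avoids $S$, lemma \ref{lem:access} and the Markov property give
\[
c\,\E_p\int_0^{e_r}\mathbf 1_{K'}(B_t)\,dt\leq\E_p\int_0^{e_r}\big(A_{t+1}(g)-A_t(g)\big)\,dt\leq\E_pA_{e_r+1}(g)\leq N_r(g)+C.
\]
Near a singular point $q$, apply \eqref{eq:jensen} to $\|z-q\|^2$ multiplied by a cut-off function. This bounds the mass near $q$ by a constant plus a multiple of the mass on a compact set avoiding $S$.
\end{proof}

So the currents $N_r/N_r(g)$ have limit points on $\C^2$. These are positive and directed, and they take the value $1$ on $g$. They are $\ddc$-closed, since $|N_r(\ddc f)|\leq2\sup|f|$. This proves existence.

\subsection{Uniqueness and equidistribution}
Let $T$ be any non-zero harmonic current on $\C^2$ and $g$ a reference form. Let $X_1,X_2,\dots$ be the positions of the path at the jumps of a Poisson process of intensity $dA_t(g)$. They form a Markov chain with transition operator
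\[
\Pi f(p)=\E_p\int_0^\infty e^{-A_t(g)}f(B_t)\,dA_t(g),
\]
and $\Pi1=1$ by proposition \ref{prop:rec}.

\begin{lem}\label{lem:stationary}
The probability measure $\nu=(T\wedge g)/T(g)$ is stationary for $\Pi$.
\end{lem}

\begin{proof}
Let $f$ be continuous with $0\leq f\leq1$, and let $U\Subset\C^2\setminus S$ be open. Define $F$ like $\Pi f$, but with the integral stopped at the exit from $U$. This is a bounded Borel function which vanishes outside $U$. By the Markov property,
\[
F(p)\leq\E_p\int_0^te^{-A_s(g)}f(B_s)\,dA_s(g)+\E_p\big[e^{-A_t(g)}F(B_t)\big].
\]
Integrate against a non-negative test function on a leaf, use the symmetry of the Feynman-Kac semigroup, and let $t\to0$. We find that $\ddc F\geq(F-f)g$ on each leaf, in the sense of distributions.

Choose finitely many cut-off functions $\chi_i\geq0$ supported in flow boxes, with $\sum\chi_i\leq1$ everywhere and $\sum\chi_i=1$ near $\overline U$. In the $i$-th box write $T=\int h_\eta[V_\eta]\,d\mu_i(\eta)$. Testing the inequality against the functions $\chi_ih_\eta$ gives
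\[
\sum_i\int d\mu_i(\eta)\int_{V_\eta}F\,\ddc(\chi_ih_\eta)\geq T(Fg)-T(fg).
\]
By Harnack's inequality, the left-hand side is the integral of $F$ against a finite signed measure. On a smooth function $F'$ supported near $\overline U$, this measure takes the value $T(\ddc F')=0$. So it vanishes near $\overline U$, and $\nu(F)\leq\nu(f)$.

Letting $U$ increase to $\C^2\setminus S$ gives $\nu(\Pi f)\leq\nu(f)$. The same inequality for $1-f$ gives equality.
\end{proof}

Let $\alpha$ be a test form with $|\alpha|\leq Cg$, and let $f$ be the ratio $\alpha/g$ along the leaves. Start the path with law $\nu$. By Birkhoff's theorem, $\frac1n\sum_{k\leq n}f(X_k)$ converges almost surely, to a limit of expectation $\nu(f)=T(\alpha)/T(g)$.

The sum of the $f(X_k)$ over the jumps before time $t$ differs from $A_t(\alpha)$ by a martingale of bracket at most $CA_t(g)$, hence by $o(A_t(g))$. Likewise the number of these jumps is equivalent to $A_t(g)$. So $A_t(\alpha)/A_t(g)$ converges almost surely to the same limit.

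On the other hand, by lemma \ref{lem:constant} applied to $\pm\alpha$, the upper and lower limits of this ratio are constants which do not depend on the starting point. Both must therefore equal $T(\alpha)/T(g)$. We have shown that for \emph{every} regular $p\in\C^2$,
\begin{equation}\label{eq:ratio}
A_t(\alpha)/A_t(g)\longrightarrow T(\alpha)/T(g)\qquad\Prob_p\text{-almost surely.}
\end{equation}

The left-hand side does not involve $T$. Since $g$ can be chosen positive on any given compact set, $T$ is unique up to a constant. Applying \eqref{eq:ratio} to two forms dominated by a third and dividing removes the restriction $|\alpha|\leq Cg$.

Uniqueness shows that
\begin{equation}\label{eq:nev}
N_r^p/N_r^p(g)\longrightarrow T/T(g)\qquad\text{on }\C^2
\end{equation}
for every $p$. Taking $p=o$, we see that the support of $T$ is $\M$. It remains to prove the statements about rates. By \eqref{eq:ratio} and \eqref{eq:nev}, we are free to change the reference form in each of them.

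\subsection{The exponent}
We first extend the functions of proposition \ref{prop:lyap} to $\C^2$.

For $s<\beta$, put $\Psi_s:=\vartheta(b-b_s)\Phi_s+1-\vartheta(b-b_s)$. For a suitable reference form $g$,
\begin{equation}\label{eq:super}
\Psi_s\geq c(1+u)^s,\qquad \ddc\Psi_s\leq-c(1+u)^{s-1}\omega+Cg.
\end{equation}

For $\beta<s<1$, choose $M\geq1$ larger than $\Phi_s$ on $\{b_s\leq b\leq b_s+1\}$. Put $\Psi_s:=\max(\Phi_s,M)$ on $\{b\geq b_s\}$, and $\Psi_s:=M$ elsewhere. By lemma \ref{lem:closure}, $\M$ contains points outside the $\overline{\B_j}$ with $b$ arbitrarily large, and $\Psi_s=\Phi_s$ near such points. So for a suitable reference form $g$,
\begin{equation}\label{eq:sub}
1\leq\Psi_s\leq C(1+u)^s,\qquad \ddc\Psi_s\geq g.
\end{equation}

Since $\ddc u=\omega$ and $u\geq0$, every finite stopping time $\tau'$ satisfies $\E_pu(B_{\tau'})\leq u(p)+\E_pA_{\tau'}(\omega)$. By \eqref{eq:sub}, localisation and concavity, it follows that
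\begin{equation}\label{eq:upper}
\E_pA_{\tau'}(g)\leq C\big(1+u(p)+\E_pA_{\tau'}(\omega)\big)^s\qquad(\beta<s<1).
\end{equation}

\begin{proof}[End of the proof of theorem \ref{thm:main}]
For $s<\beta$, \eqref{eq:super} and \eqref{eq:jensen} give $N_r((1+u)^{s-1}\omega)\leq C(N_r(g)+1)$. By \eqref{eq:nev}, $T((1+u)^{s-1}\omega)$ is finite. So the mass of $T$ on $\{u\leq L\}$ is at most $CL^{1-s}$.

For $\beta<s<1$ and $L$ large, consider
\[
f:=\max(\Psi_s,L^{s-1}u)-L^{s-1}u.
\]
By \eqref{eq:sub}, this function is bounded, it vanishes near $\{u\geq CL\}$, and $\ddc f\geq g-L^{s-1}\mathbf 1_{\{u\leq CL\}}\omega$. Apply \eqref{eq:jensen} to $f$, divide by $N_r(g)$ and let $r\to1$. We find that the mass of $T$ on $\{u\leq CL\}$ is at least $T(g)L^{1-s}$. Since $u\sim\log\|z\|$, letting $s$ tend to $\beta$ on both sides concludes.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{thm:random}]
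Let $\eps>0$. First take $s>\beta$, and apply \eqref{eq:upper} at the time when $A(\omega)$ reaches $n$. At that time, $A(g)$ exceeds $n^{s+\eps}$ with probability $O(n^{-\eps})$. By the Borel-Cantelli lemma along powers of $2$, almost surely $A_t(g)=O(A_t(\omega)^{s+\eps})$.

Now take $s<\beta$. Let $\tau'$ be the time at which $A(g)$ reaches $n$, and $\tau''$ the time at which $u$ reaches $L>u(p)$. By \eqref{eq:super}, $\Prob_p(\tau''\leq\tau')=O(nL^{-s})$. Since $\ddc u=\omega$, we also have $\E_pA_{\tau''}(\omega)\leq L$. Therefore
\[
\Prob_p\big(A_{\tau'}(\omega)>L^{1+\eps}\big)=O(nL^{-s}+L^{-\eps}).
\]
Take $L=n^{(1+\eps)/s}$ and apply the Borel-Cantelli lemma along powers of $2$. Almost surely $A_t(\omega)=O(A_t(g)^{(1+\eps)^2/s})$. Letting $\eps\to0$ and $s\to\beta$ gives $\log A_t(g)/\log A_t(\omega)\to\beta$.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{thm:birkhoff}]
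Put $R=\log\frac1{1-r}$, with $r$ close to $1$. The form $\phi^*\omega$ is bounded by a constant times the Poincar\'e form, which is a multiple of $\ddc\big({-\log(1-|\zeta|^2)}\big)$. So, starting from any point of $\Disk(r)$, the expectation of $A(\omega)$ at the exit from $\Disk(r)$ is at most $CR$. This gives $N_r(\omega)\leq CR$. By the Markov property it also gives $\E_p[A_{e_r}(\omega)^2]\leq CR^2$.

For the lower bound write $\phi^*\sigma=e^{2v}\,i\,d\zeta\wedge d\overline\zeta$. The discs $\zeta\mapsto\varphi_q^\zeta(q)$ of section \ref{sect:similarity} have a fixed radius. By the Schwarz lemma, the Poincar\'e form is thus at most $C\sigma$, and $v\geq R-C$ on $|\zeta|=r$. The curvature of $\sigma$ vanishes near $S$, so $\ddc v\leq C\phi^*\omega$. Jensen's formula now gives $N_r(\omega)\geq cR$ for $r$ close to $1$.

By \eqref{eq:upper}, $N_r(g)=O(R^s)$ for every $s>\beta$. In the other direction, the Paley-Zygmund inequality gives $\Prob_p(A_{e_r}(\omega)\geq cR)\geq c$. For $s<\beta$, theorem \ref{thm:random} shows that $A_{e_r}(g)\geq A_{e_r}(\omega)^s$ with probability tending to $1$. Hence $N_r(g)=\E_pA_{e_r}(g)\geq cR^s$.
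\end{proof}

\end{document}
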